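# Global well-posedness of the KdV hierarchy without decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every equation of the KdV hierarchy is globally well-posed in a scale of Banach spaces $X^s$, $s\ge-1$, that imposes no decay, periodicity or spectral condition. For the equation of order $2N+1$, the space $X^{-1}$ contains $H^{-1}(\mathbb R)+H^{\sigma}_{\rm ul}(\mathbb R)$ for every $\sigma>N-1$. In particular, KdV has a global solution for every bounded, uniformly Hölder initial datum. Solutions are unique in an intrinsically defined class, and well-posedness fails for every $s<-1$.

## 1. Introduction

Define differential polynomials by $G_{-1}=\frac12$ and
$$G_{n+1}'=(-\partial^3+4q\partial+2q')G_n,\qquad G_{n+1}(0)=0 .$$
Fix $N\ge1$. We study real solutions on the line of
$$q_t=G_N(q)' .\tag{KdV$_N$}$$
For $N=1$ this is $q_t=-q'''+6qq'$. For $N=2$ it is the fifth-order equation of [BKV].

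### Previous results

*Decaying data.* Global well-posedness in $H^{-1}(\mathbb R)$ is due to Killip–Vişan [KV] for $N=1$, Bringmann–Killip–Vişan [BKV] for $N=2$, and Klaus–Koch–Liu [KKL] for all $N$. Molinet [Mo] proved that this is optimal for $N=1$. The authors of [BKV] conjectured optimality for $N=2$ and asked for an intrinsic characterization of the solutions. In the decaying case, [KKL] prove uniqueness of weak solutions of the associated Gardner equations, and Ouyang [O] proves uniqueness of Green solutions for $N=1$.

*Structured non-decaying data.* There are global results for periodic data [KT, KKL], white noise [KMV], perturbations of certain smooth backgrounds [L], and almost periodic data under smallness or spectral hypotheses [DG, BDGL].

*General non-decaying data.* The best existence theorem I know is due to Zhang [Z], building on Kotani [Ko]: data in $W^{4N+1,\infty}$ have global classical solutions. This requires five bounded derivatives for KdV and nine for the fifth-order equation. Chapouto–Killip–Vişan [CKV] proved that bounded solutions of KdV are unique, and emphasized the lack of a priori bounds. For the defocusing cubic NLS, Klaus [Kl] recently proved global well-posedness in $M^{\infty,1}$. His paper also describes related work of Kotani, Wang, Xu and Zhang on the NLS hierarchy at higher regularity.

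### New results

Put $\|h\|_{[R]}=\sup_{|I|=R}\|h\|_{L^2(I)}$, the supremum being over intervals. Let $h_\kappa$, $\kappa=1,2,4,\dots$, be the inhomogeneous Littlewood–Paley pieces of $h$. Waves of frequency $\kappa$ travel a distance of order $\kappa^{2N}$ in unit time, so we define
$$\|q\|_{X^s}^2=\sum_\kappa \kappa^{2s}\,\|q_\kappa\|_{[\kappa^{2N}]}^2 .$$
Writing $H^s_{\rm ul}$ for the uniformly local Sobolev spaces, we have for every $\varepsilon>0$
$$H^s(\mathbb R)+H^{s+N+\varepsilon}_{\rm ul}\subset X^s\subset H^s_{\rm ul}.\tag{1.1}$$

For $q\in H^{-1}_{\rm ul}$ and large $\tau$, the equation $q=v'+v^2-\tau^2$ has a distinguished solution $v=v_\tau[q]$ (Lemma 2.1). This Miura transformation relates (KdV$_N$) to a modified equation
$$v_t=K(v)',\tag{M$_\tau$}$$
defined in §2.2. For $N=1$, $K=-v''+2v^3-6\tau^2v$.

**Definition.** A *weak solution* of (M$_\tau$) on $[-T,T]$ is a real distributional solution, weakly continuous in time with values in $L^2_{\rm loc}$, such that
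$$\sup_{|t|\le T}\|v(t)\|_{[1]}+\sup_{|I|=1}\|v^{(N)}\|_{L^2([-T,T]\times I)}<\infty.\tag{1.2}$$
A bounded map $q:[-T,T]\to H^{-1}_{\rm ul}$ is an *admissible solution* of (KdV$_N$) if $v_\tau[q(t)]$ is a weak solution of (M$_\tau$) for all large $\tau$. A global solution is admissible if it is admissible for every $T$.

**Theorem 1.** Let $N\ge1$ and $s\ge-1$.

**(a) Existence.** Every real $q_0\in X^s$ is the initial value of an admissible solution $q\in C(\mathbb R;X^s)$. It solves (KdV$_N$) in distributions, and
$$\sup_{|t|\le T}\|q(t)\|_{X^s}+\sup_{|I|=1}\|q^{(N-1)}\|_{L^2([-T,T]\times I)}\le C(N,s,T,\|q_0\|_{X^s}).\tag{1.3}$$

**(b) Uniqueness.** Admissible solutions with the same initial value coincide. Every solution in $C_b^\infty([-T,T]\times\mathbb R)$ is admissible.

**(c) Continuity.** The solution maps form a group, and $q_0\mapsto q$ is continuous from $X^s$ to $C([-T,T];X^s)$. If a sequence of data is bounded in $X^{-1}$ and converges to $q_0$ in $H^{-1}_{\rm loc}$, then the solutions converge to $q$ in $\mathcal D'(\mathbb R^2)$. Every $q_0\in X^{-1}$ is such a limit of Schwartz functions.

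**(d) Sharpness.** There are Schwartz functions $q_{0,n},q_0$ such that $q_{0,n}\to q_0$ in $H^{s'}(\mathbb R)\subset X^{s'}$ for every $s'<-1$, but the solutions $q_n$ do not converge to $q$ in $\mathcal D'((0,T)\times\mathbb R)$ for any $T>0$.

**Corollary 2.**

1. Every datum in $H^{-1}(\mathbb R)+H^\sigma_{\rm ul}$, $\sigma>N-1$, has a unique global admissible solution.
2. Data in $C_b^\infty$ have solutions in $C_b^\infty([-T,T]\times\mathbb R)$ for every $T$.
3. If $q_0\in H^\sigma_{\rm ul}$, $\sigma>N+\frac12$, is Bohr almost periodic, then so is $q(t)$ for every $t$.

For KdV, the first statement covers $\operatorname{sgn}\sin x+\operatorname{sgn}\sin\alpha x$, for which global existence was left open in [CKV]. We do not claim that this particular solution is bounded. The third statement is false without a regularity hypothesis [CKV].

The exponent $N-1$ cannot be lowered if one wants (1.3). For $\sigma$ slightly below $N-1$, the data $k^{-\sigma}\cos kx$, $k\in\mathbb N$, are bounded in $H^\sigma_{\rm ul}$. Their conserved energies $\int_0^{2\pi}(|q^{(N-1)}|^2+\cdots)$ tend to infinity, so the left side of (1.3) does too.

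Theorem 1 does not cover white noise or periodic data below $H^{N-1}$. It also does not assert uniqueness among all distributional solutions.

### Method

The powers of the Weyl function of a Dirac system solve a linear equation involving a skew-symmetric operator $D$. This operator, and conserved densities that are sums of squares, appear in Klaus's work [Kl] on bounded solutions of the cubic NLS.

We develop a dyadic Littlewood–Paley theory for $D$ and compute the flux of each piece for every flow of the hierarchy. This gives finite speed of propagation and Kato smoothing [Ka] frequency by frequency, for rough data of any size. Uniqueness comes from Liouville's theorem applied to a spacetime transfer matrix, in the spirit of Bennewitz's proof of the Borg–Marchenko theorem [Be].

The only well-posedness result we use is the classical fact that Schwartz data have global solutions of (KdV$_N$), lying in $C^\infty_b([-T,T]\times\mathbb R)$ for each $T$. See [KKL] and the references there.

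## 2. Preliminaries

### 2.1 Norms and the Miura map

Convolution with a finite measure is bounded in each $\|\cdot\|_{[R]}$. For $R\ge1$,
$$\|h\|_{[R']}\lesssim(1+R'/R)^{1/2}\|h\|_{[R]},\qquad \|h_{\ge\nu}\|_{[R]}^2\lesssim\sum_{\kappa\ge\nu}\|h_\kappa\|_{[R]}^2.\tag{2.1}$$
The second bound follows from Plancherel's theorem after multiplication by a band-limited cutoff of width $R$.

If $|\rho(x)|\lesssim(1+\kappa|x|)^{-4}$ with $\kappa\ge1$, then Cauchy–Schwarz gives $|\rho*(gh)|^2\lesssim\|g\|_{[1]}^2\,|\rho|*|h|^2$. Hence
$$\|\rho*(gh)\|_{[R]}\lesssim\kappa^{-1/2}\|g\|_{[1]}\|h\|_{[R]}.\tag{2.2}$$
The same holds with the norm of $L^2((1+x^2)^{-1}dx)$ in place of $\|\cdot\|_{[R]}$.

A *weight* is a dyadic sequence with $\theta_1=1$ and $\theta_\kappa\le\theta_{2\kappa}\le2^r\theta_\kappa$ for some integer $r\ge0$. Let $Y_\theta$ be the space with norm
$$\|v\|_\theta^2=\sum_\kappa\theta_\kappa^2\|v_\kappa\|^2_{[\kappa^{2N}]},$$
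and put $X_\theta=(\partial+1)Y_\theta$. Thus $X_\theta=X^s$ when $\theta_\kappa=\kappa^{s+1}$. By (2.1),
$$\|v_{\ge\nu}\|_{[\nu^{2N}]}\lesssim\theta_\nu^{-1}\|v\|_\theta.\tag{2.3}$$

**Lemma 2.1.** Let $M\ge1$ and $\tau\ge CM^2$. If $\|q\|_{H^{-1}_{\rm ul}}\le M$, then $q=v'+v^2-\tau^2$ has exactly one solution $v=v_\tau[q]$ with $\|v-\tau\|_{[1]}\le c\tau^{1/2}$. It satisfies $\|v-\tau\|_{[1]}\lesssim M$.

On this ball, $v_\tau$ is continuous from $H^{-1}_{\rm loc}$ to $L^2_{\rm loc}$. It is also Lipschitz from the ball of radius $M$ in $X_\theta$ into $Y_\theta$, with $C$ depending on $r$. Conversely, $v\mapsto v'+v^2-\tau^2$ is Lipschitz from bounded subsets of $Y_\theta$ into $X_\theta$.

*Proof.* The equation for $w=v-\tau$ is $w=(\partial+2\tau)^{-1}(q-w^2)$. The operator $(\partial+2\tau)^{-1}(\partial+1)$ is convolution with a measure of mass at most 2. By (2.2), we have a contraction in $\|\cdot\|_{[1]}$. The weighted version of (2.2) gives the local continuity.

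In $(gh)_\kappa$, at least one factor has frequency $\gtrsim\kappa$. So (2.2) and (2.3) give
$$\theta_\kappa\|(gh)_\kappa\|_{[\kappa^{2N}]}\lesssim\kappa^{1/2}\|g\|_\theta\|h\|_\theta .$$
Therefore $\|(\partial+2\tau)^{-1}(gh)\|_\theta\lesssim\tau^{-1/2}\|g\|_\theta\|h\|_\theta$ for all $\tau\ge\frac12$. This proves the remaining claims. ∎

### 2.2 The modified equation

Fix $\tau\ge0$ and substitute $q=v'+v^2-\tau^2$. For $\kappa\in\mathbb C$ set
$$\mathfrak b=\sum_{j=0}^N(-\kappa^2-4\tau^2)^{N-j}G_{j-1}(q),\qquad \mathfrak a=2v\mathfrak b-\mathfrak b',\qquad K=\mathfrak a|_{\kappa=0},\qquad \mathfrak c=\frac{(\mathfrak a-K)'}\kappa .$$
These are polynomials in $\kappa$, $v$ and the derivatives of $v$. As is classical, $K$ is a linear combination of the fluxes of the defocusing mKdV hierarchy, so it is odd in $v$.

We have $(\partial+2v)\partial(2v-\partial)=-\partial^3+4(q+\tau^2)\partial+2q'$. The recursion for $G_n$ therefore gives
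$$(\partial+2v)\mathfrak a'=G_N(q)'-\kappa^2\mathfrak b',\qquad(\partial+2v)K'=G_N(q)'.\tag{2.4}$$
Put $A=\kappa\mathfrak b+\mathfrak c$, $B=\mathfrak a+\mathfrak c$, $\check B=\mathfrak a-\mathfrak c$, and
$$U=\begin{pmatrix}\kappa/2&v\\ v&-\kappa/2\end{pmatrix},\qquad V=\begin{pmatrix}A&B\\ \check B&-A\end{pmatrix}.$$
Then $A$ is odd in $\kappa$ and $\check B(\kappa)=B(-\kappa)$. From (2.4) and the definitions,
$$A'=v(\check B-B),\qquad B'=K'+\kappa B-2vA,\qquad\check B'=K'+2vA-\kappa\check B.\tag{2.5}$$
In terms of the Pauli matrices, this says $V'-[U,V]=K'\sigma_1$. So (M$_\tau$) is the compatibility condition for
$$\psi'=U\psi,\qquad\psi_t=V\psi.\tag{2.6}$$

Give $v^{(j)}$ *rank* $j+1$, give $\kappa$ rank 1, and give constants rank 0. Then $V$ has rank at most $2N+1$. Moreover $V|_{v=0}=\omega(\kappa)\sigma_3$, where $\omega=\frac12(-1)^N\kappa^{2N+1}+\cdots$ is an odd polynomial. Throughout,
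$$p=2N+2,\qquad\mathcal V=1+\sum_{j=0}^N|v^{(j)}|^{1/(j+1)} .$$

A monomial of rank at most $p$ has at most one factor with more than $N$ derivatives. Moving the excess derivatives off that factor, we can write any differential polynomial $P$ of rank at most $w\le p$ as
$$P=\sum_{0\le j\le(w-N-1)_+}\partial^jP_j,\qquad|P_j|\lesssim\mathcal V^{w-j}.\tag{2.7}$$
Here $P_j$ is a polynomial in $v,\dots,v^{(N)}$ of rank at most $w-j$.

On a unit interval, the Gagliardo–Nirenberg inequality gives
$$\int_I\mathcal V^p\lesssim1+\sum_{j\le N}\int_I|v^{(j)}|^{\frac{4N+2}{2j+1}}\le C(\|v\|_{[1]})\Big(1+\int_I|v^{(N)}|^2\Big).\tag{2.8}$$
Thus $K(v)$, $V$ and $G_N(q)$ are well-defined spacetime distributions under (1.2).

**Lemma 2.2.** If $v$ is a weak solution of (M$_\tau$), then $q=v'+v^2-\tau^2$ solves (KdV$_N$) in distributions.

*Proof.* Let $v_\varepsilon$ be the mollification of $v$ in $x$, and let $q^\varepsilon$ be its Miura image. Put
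$$e_\varepsilon=\partial_tv_\varepsilon-K(v_\varepsilon)'=\big(K(v)_\varepsilon-K(v_\varepsilon)\big)' .$$
By (2.4), $q^\varepsilon_t-G_N(q^\varepsilon)'=(\partial+2v_\varepsilon)e_\varepsilon$. By (2.7) and (2.8), the left side tends to $q_t-G_N(q)'$, and $e_\varepsilon\to0$.

Since $K$ is odd, only monomials with at least three factors contribute to $e_\varepsilon$. For these, $j\le N-1$ in (2.7), and (2.8) puts $P_j$ in $L^\rho_{\rm loc}$ with $1/\rho=(2N-j-\frac12)/(2N+1)$. This exponent is dual to that of $v^{(j+1)}$ in (2.8). Hence $v_\varepsilon e_\varepsilon\to0$ too. ∎

**Lemma 2.3.** Let $q\in C_b^\infty([-T,T]\times\mathbb R)$ solve (KdV$_N$), and suppose $q(0)=v_0'+v_0^2-\tau^2$ with $v_0\in L^2_{\rm loc}(\mathbb R)$ real. Then $q=v'+v^2-\tau^2$ for a solution $v\in C_b^\infty([-T,T]\times\mathbb R)$ of (M$_\tau$) with $v(0)=v_0$.

If $v_0=v_\tau[q(0)]$ and $\tau$ is large in terms of $\sup_t\|q(t)\|_{H^{-1}_{\rm ul}}$, then $v(t)=v_\tau[q(t)]$.

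*Proof.* The function $\mathfrak b_0=\mathfrak b|_{\kappa=0}$ depends only on $q$. Solve the transport equation $\varphi_t=2\mathfrak b_0\varphi'-\mathfrak b_0'\varphi$ with $\varphi(0)=\exp\int_0^xv_0$. Then $\varphi>0$.

The function $E=\varphi''-(q+\tau^2)\varphi$ satisfies $E_t=2\mathfrak b_0E'+3\mathfrak b_0'E$ and $E(0)=0$, so it vanishes. Thus $v=\varphi'/\varphi$ solves (M$_\tau$) and $v'=q+\tau^2-v^2$. Any solution of this Riccati equation on all of $\mathbb R$ obeys $v^2\le\sup|q+\tau^2|$, so it lies in $C_b^\infty$.

In the last assertion, $\varphi(t)$ and $\exp\int_0^xv_\tau[q(t)]$ solve the same Schrödinger equation. Both tend to zero at $-\infty$ together with their derivatives, so their Wronskian vanishes. ∎

### 2.3 The Weyl function and the operator $D$

Let $v\in L^2_{\rm ul}$ be real and let $\pm\operatorname{Re}\kappa>0$. By Weyl's limit point theorem for Dirac systems, $\psi'=U\psi$ has a solution that is square integrable at $\mp\infty$, unique up to a factor. The ratio $f=\psi_2/\psi_1$ is holomorphic in $\kappa$.

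The identity $(|\psi_1|^2-|\psi_2|^2)'=\operatorname{Re}\kappa\,|\psi|^2$ shows that $|f|<1$. For bounded $v$ it shows that $\sup_x|f|<1$, locally uniformly in $\kappa$. The Riccati equation for $f$, and its integrated form, give
$$f'+\kappa f=v(1-f^2),\qquad\|f\|_\infty\lesssim\sup_{|I|=1/|\operatorname{Re}\kappa|}\int_I|v| .\tag{2.9}$$

Now let $v\in C_b^\infty$. On sequences of functions $\mathbf w=(w_n)_{n\ge1}$, with the convention $w_0=0$, define
$$(D\mathbf w)_n=\tfrac1nw_n'+v\,(w_{n+1}-w_{n-1}),\qquad(\mathsf n\mathbf w)_n=nw_n .$$
Put $\mathbf u=(v,0,0,\dots)$ and $\mathbf f=(f,f^2,f^3,\dots)$. The Riccati equation says exactly that
$$(D+\kappa)\mathbf f=\mathbf u .$$

For a rational function $F(\zeta)$ without imaginary poles, define $[F]$ by linearity from
$$[\zeta^j]=D^j\mathbf u,\qquad[(\zeta+\kappa)^{-1-j}]=\tfrac1{j!}(-\partial_\kappa)^j\mathbf f .$$
Then $[\zeta F]=D[F]$, so $[F]$ plays the role of $F(D)\mathbf u$. The sequence $[F]$ and its $x$-derivatives decay exponentially in $n$, uniformly in $x$. This justifies the manipulations below.

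We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $\ell^2$. For positive integrable $\phi$, put $\|\mathbf w\|_\phi^2=\int\phi|\mathbf w|^2$. The basic identity is
$$\langle D\mathbf w,\mathbf z\rangle+\langle\mathbf w,D\mathbf z\rangle=\partial_x\langle\mathsf n^{-1}\mathbf w,\mathbf z\rangle.\tag{2.10}$$
If $|\phi'|\le\frac12|\operatorname{Re}\kappa|\phi$, it gives
$$\Big|\operatorname{Re}\int\phi\langle(D+\kappa)\mathbf w,\mathbf w\rangle\Big|\ge\tfrac12|\operatorname{Re}\kappa|\,\|\mathbf w\|_\phi^2,\qquad\Big\|\Big[\frac F{\zeta+\kappa}\Big]\Big\|_\phi\le\frac2{|\operatorname{Re}\kappa|}\|[F]\|_\phi.\tag{2.11}$$
If $|\phi'|\le\phi$, it gives
$$\sup_x\,\phi\,\langle\mathsf n^{-1}\mathbf w,\mathbf w\rangle\le\|\mathbf w\|_\phi^2+2\|\mathbf w\|_\phi\|D\mathbf w\|_\phi.\tag{2.12}$$
Finally, solving the definition of $D$ for $\mathbf w'$ and iterating yields
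$$|\partial^i\mathbf w|\lesssim\sum_{c\le i}\mathcal V^{i-c}\,|\mathsf n^iD^c\mathbf w|\qquad(i\le N).\tag{2.13}$$
To bound $\partial^iw_1$, only the first $i+1$ components on the right are needed.

## 3. The a priori estimate

**Theorem 3.1.** Let $\tau\ge0$, $T,M\ge1$, and let $\theta$ be a weight. Every solution $v\in C_b^\infty([-T,T]\times\mathbb R)$ of (M$_\tau$) with $\|v(0)\|_\theta\le M$ satisfies
$$\sup_{|t|\le T}\|v(t)\|_\theta+\sup_{|I|=1}\int_{-T}^T\!\int_I\mathcal V^p\le C(N,r,\tau,T,M).$$

In this section, implicit constants depend only on $N,r,\tau$. For $\kappa\ge2$ put
$$y_\kappa=\frac\kappa{\zeta+\kappa},\qquad z_\kappa=1-y_\kappa,\qquad Q_\kappa=(y_\kappa z_\kappa)^m,\qquad m=4(N+r+2)^2 .$$
By (2.11), multiplying $F$ by a fixed polynomial in $y_\kappa$ increases $\|[F]\|_\phi$ by at most a constant factor. We call finite sums of products of such factors *bounded multipliers*.

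Let $\kappa_0\ge2$ be a dyadic number, to be chosen large. For dyadic $\kappa\ge\kappa_0$ define
$$F_{\kappa_0}=y_{\kappa_0}^mz_{\kappa_0}^N,\qquad F_\kappa=Q_\kappa\quad(\kappa>\kappa_0),\qquad F_{\kappa,c}=(\zeta/\kappa)^cF_\kappa .$$
Since $\zeta/\kappa=z_\kappa/y_\kappa$, each $F_{\kappa,c}$ with $0\le c\le2N+1$ is a polynomial in $y_\kappa$ without constant term.

### 3.1 Four lemmas

**Lemma 3.2 (Littlewood–Paley theory).** Let $|\phi'|\le\phi$, $0\le c\le2N+1$ and $d\in\{0,N\}$. Put $\gamma_{\kappa\mu}=\min(\kappa/\mu,\mu/\kappa)^{m-2N-1}$. Then
$$\|[F_{\kappa,c}]\|_\phi\lesssim\gamma_{\kappa\kappa_0}\|[F_{\kappa_0}]\|_\phi+\sum_{\mu>\kappa_0}\gamma_{\kappa\mu}\|[F_{\mu,d}]\|_\phi,\tag{3.1}$$
$$\|[z_{\kappa_0}^N]\|_\phi^2\lesssim\sum_{\kappa\ge\kappa_0}\|[F_\kappa]\|_\phi^2,\qquad\|[\zeta^N]\|_\phi^2\lesssim\sum_{\kappa\ge\kappa_0}\kappa^{2N}\|[F_\kappa]\|_\phi^2.\tag{3.2}$$

*Proof.* Choose a polynomial $P(y)$ such that $y^{2m}$ divides $P$ and $(1-y)^{2m}$ divides $1-P$. Put $\Delta_{\kappa_0}=P(y_{\kappa_0})$, and $\Delta_\mu=P(y_\mu)-P(y_{\mu/2})$ for $\mu>\kappa_0$. Since $1-P(y_\mu)$ is $\zeta/\mu$ times a bounded multiplier, we have $[F]=\sum_\mu[F\Delta_\mu]$ in $\|\cdot\|_\phi$.

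For $\mu>\kappa_0$, the function $\Delta_\mu$ vanishes to order $2m$ at $0$ and at $\infty$. By partial fractions, $\Delta_\mu/Q_\mu^2$ is therefore a fixed polynomial in $y_\mu$ and $y_{\mu/2}$. Up to a bounded multiplier, $F_{\kappa,c}\Delta_\mu$ equals
$$F_{\mu,d}\cdot F_{\kappa,c}\,y_\mu^{m+d}z_\mu^{m-d}.$$
Apply the identity $y_\alpha z_\beta=(\alpha/\beta)\,y_\beta z_\alpha$ repeatedly to the second factor, with $\alpha=\min(\kappa,\mu)$ and $\beta=\max(\kappa,\mu)$. This extracts $\gamma_{\kappa\mu}$.

For $\mu=\kappa_0<\kappa$, the same identity applied to $y_{\kappa_0}^{2m}z_\kappa^m$ produces $(\kappa_0/\kappa)^mF_{\kappa_0}$ times a bounded multiplier. The case $\mu=\kappa=\kappa_0$ is immediate. This proves (3.1).

For (3.2), let $F=z_{\kappa_0}^N$ and $e_\kappa=\|[F_\kappa]\|_\phi$, or let $F=\zeta^N$ and $e_\kappa=\kappa^N\|[F_\kappa]\|_\phi$. Then $\|[(\zeta/\kappa)^iF\Delta_\kappa]\|_\phi\lesssim e_\kappa$ for $i=0,1$, and also for $i=-1$ if $\kappa>\kappa_0$. For $\mu<\kappa$, use (2.10) to move one $D$ from the $\kappa$ piece to the $\mu$ piece:
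$$\Big|\int\phi\,\langle[F\Delta_\kappa],[F\Delta_\mu]\rangle\Big|\lesssim\frac\mu\kappa\,e_\kappa e_\mu .$$
Schur's test finishes the proof. ∎

**Lemma 3.3 (coercivity).** For unit intervals $I$, and for $\phi=\operatorname{sech}(\lambda(x-x_0)/2)$ with $\lambda\ge2$,
$$\int_I\mathcal V^p\lesssim1+\int_I|[\zeta^N]|^2,\qquad\|\mathbf u\|_\phi\lesssim\lambda^{1/2}+\|[z_\lambda^N]\|_\phi.\tag{3.3}$$

*Proof.* Component $N+1$ of $D^N\mathbf u$ is $\pm v^{N+1}$. Component 1 is $v^{(N)}$ plus a polynomial of rank $N+1$ in lower derivatives. For $0<j<N$, the Gagliardo–Nirenberg inequality gives
$$\int_I|v^{(j)}|^{p/(j+1)}\le\varepsilon\int_I|v^{(N)}|^2+C_\varepsilon\int_I(1+|v|^p).$$
The first bound follows.

For the second, apply (2.11) to $\mathbf w=\mathbf f(\lambda)$ and use $|f|<1$:
$$\|[y_\lambda]\|_\phi^2=\lambda^2\|\mathbf f\|_\phi^2\le2\lambda\int\phi|v|\lesssim\lambda^{1/2}\|\mathbf u\|_\phi .$$
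Since $1-z_\lambda^N$ is $y_\lambda$ times a bounded multiplier, we get $\|\mathbf u\|_\phi\lesssim\|[z_\lambda^N]\|_\phi+\lambda^{1/4}\|\mathbf u\|_\phi^{1/2}$. ∎

**Lemma 3.4 (flux).** Let $v$ be as in Theorem 3.1, and put
$$\mathbf w=[F_\kappa],\qquad Z_\kappa=\sum_{c=0}^{2N}\big|\mathsf n^N[F_{\kappa,c}]\big| .$$
There is a bounded function $J_\kappa$ with $\partial_t|\mathbf w|^2=J_\kappa'$. If $|\chi^{(i)}|\lesssim\phi$ for $0\le i\le N$, and $0<\delta\le1$, then
$$\Big|\int\chi\big(J_\kappa-(2N+1)|D^N\mathbf w|^2\big)\Big|\lesssim\int\phi\,\big(\delta\kappa^{2N}+\delta^{-2N-1}\kappa^{-2}\mathcal V^p\big)Z_\kappa^2.\tag{3.4}$$

*Proof.* For a spectral parameter $k>0$, evolve the initial Weyl solution by (2.6). Since $V$ is bounded, it remains square integrable at $-\infty$, so it remains the Weyl solution.

For $k,l>0$ put $f=f(k)$, $h=f(l)$ and $W=\psi_1(k)\psi_1(l)-\psi_2(k)\psi_2(l)$. By (2.6),
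$$\frac{W'}W=(k+l)\Big(\frac12+\frac{fh}{1-fh}\Big),\qquad\frac{W_t}W=(k+l)\,\frac{\alpha\,(1+fh)+\beta(k,l)f+\beta(l,k)h}{1-fh},$$
where
$$\alpha=\frac{A(k)+A(l)}{k+l}=\sum\alpha_{ab}k^al^b,\qquad\beta(k,l)=\frac{B(k)-B(-l)}{k+l}=\sum\beta_{ab}k^al^b .$$
Both are polynomials, and $\alpha_{ab},\beta_{ab}$ have rank at most $2N-a-b$. Equating mixed derivatives of $\log W$ gives
$$\partial_t\sum_{n\ge1}f^nh^n=\partial_x\,\frac{\alpha\,(1+fh)+\beta(k,l)f+\beta(l,k)h}{1-fh}.\tag{3.5}$$

Let $\Lambda$ be the finite linear combination of the functionals $\partial_k^j|_{k=\kappa}$ for which $\Lambda((\zeta+k)^{-1})=F_\kappa(\zeta)$. Since $F_\kappa=O(\zeta^{-m})$ at infinity, $\Lambda$ annihilates polynomials of degree at most $m-2$. Consequently
$$\Lambda(k^af^n)=((-D)^a\mathbf w)_n\qquad(a\le2N,\ n\ge0),$$
both sides being zero for $n=0$. Expand (3.5) in geometric series and apply $\Lambda$ in both $k$ and $l$. This gives $\partial_t|\mathbf w|^2=J_\kappa'$ with
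$$J_\kappa=2\sum_{a+b\le2N}(-1)^{a+b}\sum_{n\ge1}\big(\alpha_{ab}(D^a\mathbf w)_n+\beta_{ab}(D^a\mathbf w)_{n+1}\big)(D^b\mathbf w)_n .$$

If $a+b=2N$, then $\beta_{ab}=0$ and $\alpha_{ab}=\frac12(-1)^{N+a}$. By (2.10), each of these $2N+1$ terms contributes $\int\chi|D^N\mathbf w|^2+O(\kappa^{2N-1}\int\phi Z_\kappa^2)$.

If $a+b<2N$, decompose $\alpha_{ab}$ and $\beta_{ab}$ by (2.7). Integrate by parts, at most $(N-1-a-b)_+$ times, and use (2.13). The result is bounded by
$$\sum_{i=1}^{2N}\int\phi\,\mathcal V^i\kappa^{2N-i}Z_\kappa^2 .$$
Splitting into the regions $\mathcal V\le\delta\kappa$ and $\mathcal V>\delta\kappa$ gives (3.4). ∎

We must also compare $[Q_\kappa]$ with the Fourier multiplier $Q_\kappa(\partial)v$. For the latter, Young's inequality gives
$$\|v_\kappa\|_{[R]}\lesssim\|Q_\kappa(\partial)v\|_{[R]}\lesssim\sum_{\mu\ge1}\min(\kappa/\mu,\mu/\kappa)^m\|v_\mu\|_{[R]}\qquad(\kappa\ge2).\tag{3.6}$$

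**Lemma 3.5 (comparison).** Let $v\in C_b^\infty$, $L=1+\|v\|_{[1]}$ and $\kappa\ge CL^4$. Then
$$\theta_\kappa\big\|[Q_\kappa]-(Q_\kappa(\partial)v,0,\dots)\big\|_{[\kappa^{2N}]}\lesssim L\kappa^{-1/4}(1+\|v\|_\theta),\tag{3.7}$$
$$\|[y_\kappa^mz_\kappa^N]\|_{[\kappa^{2N}]}\le C(\|v\|_\theta)\log\kappa.\tag{3.8}$$

*Proof.* Let $g=v_{<\nu}$ and $R=\kappa^{2N}$. Subscripts $v$ and $g$ indicate the potential. For $|k-\kappa|\le\kappa/2$, (2.9) gives $|f_v|+|f_g|\lesssim L\kappa^{-1/2}$. The difference $d=f_v-f_g$ solves
$$(\partial+k)d=(v-g)(1-f_v^2)-g(f_v+f_g)d .$$
By (2.2),
$$\|d\|_{[R]}\lesssim\kappa^{-1}\|v-g\|_{[R]},\qquad\|d-(\partial+k)^{-1}(v-g)\|_{[R]}\lesssim L^2\kappa^{-2}\|v-g\|_{[R]} .$$
Also $|f_v^n-f_g^n|\le n(CL\kappa^{-1/2})^{n-1}|d|$.

For a fixed polynomial $F$ in $y_\kappa$, put $\mathcal N(v)=[F]_v-(F(\partial)v,0,\dots)$. Cauchy's formula in $k$ now gives
$$\|\mathcal N(v)-\mathcal N(g)\|_{[R]}\lesssim L\kappa^{-1/2}\|v-g\|_{[R]}.\tag{3.9}$$

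For (3.7), take $F=Q_\kappa=y_\kappa^{2m}(\zeta/\kappa)^m$ and $\nu\approx\kappa^{1-\varepsilon}$, where $\varepsilon=1/(4N+4r)$. By (2.1) and (2.3),
$$\theta_\kappa\|v-g\|_{[R]}\lesssim(\kappa/\nu)^{N+r}\|v\|_\theta\lesssim\kappa^{1/4}\|v\|_\theta .$$
Bernstein's inequality gives $|g^{(j)}|\lesssim L\nu^{j+1/2}\lesssim\nu^{j+1}$, so $|[\zeta^m]_g|\lesssim\nu^{m+1}$. Hence $\theta_\kappa\|\mathcal N(g)\|_{[R]}\lesssim\kappa^{r+N-m}\nu^{m+1}\lesssim\kappa^{-1}$, and (3.7) follows.

For (3.8), take $F=y_\kappa^mz_\kappa^N$ and $\nu=\kappa$. By (3.9) and (2.3), $\|[F]_v-[F]_g\|_{[R]}\lesssim\|v\|_\theta$. By (2.8),
$$\|[F]_g\|_{[R]}\lesssim\kappa^{-N}\|[\zeta^N]_g\|_{[R]}\le C(L)\big(1+\kappa^{-N}\|g^{(N)}\|_{[R]}\big).$$
Finally, (2.1) gives $\kappa^{-N}\|g^{(N)}\|_{[R]}\lesssim\sum_{\mu<\kappa}\|v_\mu\|_{[\mu^{2N}]}\lesssim\|v\|_\theta\log\kappa$. ∎

### 3.2 Proof of Theorem 3.1

Let $H\ge1$ be a constant to be chosen, and put
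$$\eta=\frac1{8N+4},\qquad R_\kappa=HT\kappa^{2N},\qquad\phi_\kappa=\operatorname{sech}\frac{x-x_0}{R_\kappa}.$$
Fix $T'\in[0,T]$. All suprema and integrals in time are over $|t|\le T'$. Define
$$a_\kappa=\sup_{t,x_0}\|[F_\kappa]\|_{\phi_\kappa},\qquad\tilde a_\kappa=\sum_{c=0}^{2N+1}\sup_{t,x_0}\|[F_{\kappa,c}]\|_{\phi_\kappa},$$
$$S(F)^2=\sup_{x_0}\frac1{R_{\kappa_0}}\int\|[F]\|^2_{\phi_{\kappa_0}}dt,\qquad\mathcal E=\sup_{x_0}\frac1{R_{\kappa_0}}\iint\phi_{\kappa_0}\mathcal V^p .$$
Put $\ell_{\kappa_0}=\kappa_0^NS(F_{\kappa_0})$, $\ell_\kappa=\kappa^NS(F_{\kappa,N})$ for $\kappa>\kappa_0$, and $\tilde\ell_\kappa=\kappa^N\sum_{c=0}^{2N+1}S(F_{\kappa,c})$.

Let $\|\cdot\|$ denote the square-sum norm over dyadic $\kappa\ge\kappa_0$. By (3.1), (2.1) and Schur's test,
$$\|\theta\tilde a\|\lesssim\|\theta a\|,\qquad\|\tilde a\|\lesssim\|a\|,\qquad\|\tilde\ell\|\lesssim\|\ell\|.\tag{3.10}$$
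These quantities are finite, because $Q_\kappa=y_\kappa^{2m}(\zeta/\kappa)^m$ and $v\in C_b^\infty$.

We make the bootstrap hypothesis
$$\sup_t\|v(t)\|_{[1/\kappa_0]}\le\kappa_0^{1/2-\eta},\qquad\mathcal E\le\kappa_0^{1/2}.\tag{B}$$
Both left sides are continuous in $T'$. For large $\kappa_0$, both inequalities are strict at $T'=0$. It suffices to show that (B) implies its strict form. Below, $C_1$ denotes constants that may also depend on $T$ and $M$, but not on $\kappa_0$ or $v$.

**Step 1: bounds for $Z_\kappa$.** By (B) and (2.9), $|f(k)|\lesssim\kappa^{-\eta}$ whenever $\kappa\ge\kappa_0$ and $|k-\kappa|\le\kappa/2$. Cauchy's formula gives $|[F_{\kappa,c}]_n|\lesssim\kappa(C\kappa^{-\eta})^n$. So the components with $n>(N+r+2)/\eta$ contribute $O(\kappa^{-N-r-1})$ to $Z_\kappa$. On the other components $\mathsf n$ is bounded. Using (2.12) for the second estimate, we obtain
$$Z_\kappa\lesssim\sum_{c\le2N}|[F_{\kappa,c}]|+\kappa^{-N-r-1},\qquad Z_\kappa\lesssim\kappa^{1/2}\tilde a_\kappa+\kappa^{-N-r-1}.$$

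Take $\delta=\kappa_0^{-\eta}$ in (3.4), so that $\delta^{-2N-1}=\kappa_0^{1/4}$. Use the first bound on $Z_\kappa$ in the first term of (3.4) and the second bound in the second term. For $\mu\ge\kappa_0$ we have $R_\mu^{-1}\iint\phi_\mu\mathcal V^p\lesssim\mathcal E\le\kappa_0^{1/2}$. Hence, for $\chi=\phi_\mu$ or $\chi=R_\mu\phi_\mu'$,
$$\frac1{R_\mu}\int\Big|\int\chi\big(J_\kappa-(2N+1)|D^N[F_\kappa]|^2\big)dx\Big|\,dt\lesssim\frac{\delta\kappa^{2N}}{R_\mu}\sum_{c\le2N}\int\|[F_{\kappa,c}]\|_{\phi_\mu}^2dt+\kappa_0^{-1/4}\tilde a_\kappa^2+T\kappa^{-2r-2}.\tag{3.11}$$

**Step 2: finite speed of propagation.** With $\mu=\kappa$, (3.11) gives
$$\frac1{R_\kappa}\int\Big|\int\chi J_\kappa\,dx\Big|\,dt\lesssim(H^{-1}+\kappa_0^{-1/4})\tilde a_\kappa^2+T\kappa^{-2r-2}.\tag{3.12}$$
Let $a^0_\kappa$ be the value of $a_\kappa$ for $T'=0$. Integrating the conservation law against $\phi_\kappa$ shows that $a_\kappa^2-(a^0_\kappa)^2$ is bounded by a constant times the right side of (3.12).

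Fix $H=H(N,r,\tau)$ large and take $\kappa_0$ large. Then (3.10) lets us absorb the $\tilde a$ terms:
$$\|a\|^2\lesssim\|a^0\|^2+T,\qquad\|\theta a\|^2\lesssim\|\theta a^0\|^2+T .$$
Lemma 3.5, (3.6) and (2.1) bound $a^0$. We conclude that
$$\|a\|\le C_1\log\kappa_0,\qquad\|\theta a\|\le C_1\kappa_0^r\log\kappa_0.\tag{3.13}$$

**Step 3: local smoothing.** Let
$$\Theta(x)=\int_{-\infty}^x\Big(\frac{\phi_{\kappa_0}}{R_{\kappa_0}}-\frac{\phi_\kappa}{R_\kappa}\Big).$$
The integrand has total integral zero, so $|\Theta|\lesssim\phi_\kappa$. Integrate the conservation law against $\Theta$ and use (3.12):
$$\frac1{R_{\kappa_0}}\Big|\iint\phi_{\kappa_0}J_\kappa\Big|\lesssim\tilde a_\kappa^2+T\kappa^{-2}.$$
Now (3.11) with $\mu=\kappa_0$ gives
$$\ell_\kappa^2\lesssim\delta\tilde\ell_\kappa^2+\tilde a_\kappa^2+T\kappa^{-2}\qquad(\kappa>\kappa_0).$$
Also $\ell_{\kappa_0}\lesssim a_{\kappa_0}$, by the definition of $R_{\kappa_0}$. For large $\kappa_0$, (3.10) and (3.13) therefore give $\|\tilde\ell\|\le C_1\log\kappa_0$. By (3.3) and (3.2),
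$$\mathcal E\lesssim T+\|\tilde\ell\|^2\le C_1\log^2\kappa_0 .$$
This improves the second half of (B).

**Step 4: no concentration.** Let $\lambda=\kappa_0^{2N/(2N+1)}$, so that
$$\lambda^{1/2}=(\kappa_0/\lambda)^N=\kappa_0^{1/2-2\eta}.$$
We have $z_\lambda=z_{\kappa_0}\big(1+(\kappa_0/\lambda-1)y_\lambda\big)$ and $\operatorname{sech}(\lambda(x-x_0)/2)\le\phi_{\kappa_0}$. Hence (3.3), (2.11), (3.2) and (3.13) give
$$\|v(t)\|_{[1/\kappa_0]}\le\|v(t)\|_{[1/\lambda]}\lesssim\lambda^{1/2}+(\kappa_0/\lambda)^N\|a\|\le C_1\kappa_0^{1/2-2\eta}\log\kappa_0 .$$
This improves the first half of (B). So, for a suitable $\kappa_0=\kappa_0(N,r,\tau,T,M)$, both (B) and (3.13) hold with $T'=T$.

**Step 5: conclusion.** The bound on $\mathcal E$ gives the claimed bound on $\iint\mathcal V^p$. Also, (B) gives $\|v(t)\|_{[1]}\le\kappa_0$. For $\kappa_1\ge C\kappa_0^4$, apply (3.6) and (3.7) at frequencies above $\kappa_1$:
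$$\|v(t)\|_\theta\lesssim\kappa_0\kappa_1^{N+r}+\|\theta a\|+\kappa_0\kappa_1^{-1/4}(1+\|v(t)\|_\theta).$$
The left side is finite, so a large $\kappa_1$ absorbs the last term. ∎

## 4. Uniqueness

**Theorem 4.1.** Two weak solutions of (M$_\tau$) with the same initial value coincide.

In this section, constants may depend on $T$ and on the quantity (1.2).

Let $\mathcal H$ be the algebra of continuous functions $h$ on $[-T,T]\times\mathbb R$ with $\partial^jh\in L^{p/j}_{\rm loc}$ for $1\le j\le N+1$. Convergence in $\mathcal H$ means locally uniform convergence together with convergence in these spaces. Let $\mathcal H^*$ consist of the distributions $\sum_{j=0}^{N+1}\partial^jg_j$ with $g_j\in L^{p/(p-j)}_{\rm loc}$. Convergence there means convergence of some choice of the $g_j$.

The usual product $H^{N+1}_{\rm loc}\times H^{-N-1}_{\rm loc}$, taken at almost every time, is continuous from $\mathcal H\times\mathcal H^*$ to $\mathcal H^*$. This follows from Leibniz's rule and Hölder's inequality. Mollification in $x$ then shows that the chain rule in $t$ holds for $h\in\mathcal H$ with $h_t\in\mathcal H^*$. For a weak solution, (2.7) shows that $V$ and $K'$ belong to $\mathcal H^*$.

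**Lemma 4.2.** For a weak solution $v$, the system (2.6) has a matrix solution $\Phi\in\mathcal H$, entire in $\kappa$, with $\Phi(0,0)=I$ and $\det\Phi=1$. Every solution $\psi\in\mathcal H$ of (2.6) satisfies, uniformly in $t$ and $x$,
$$|\psi(t,x)|\le\exp\big(C(1+|\kappa|)^C\big)\,|\psi(0,x)|.\tag{4.1}$$

*Proof.* Suppose that $\psi'=U\psi$ and $\psi_t=W\psi$, with $W=\sum\partial^jW_j\in\mathcal H^*$. Let $\chi\ge0$ be a bump function adapted to an interval $I$ of length $(1+|\kappa|)^{-1}$. At each time, all values of $|\psi|$ on $I$ are comparable. Also $|\partial^j\psi|\lesssim(\mathcal V+|\kappa|)^j|\psi|$ for $j\le N+1$. Therefore
$$\Big|\frac d{dt}\int\chi|\psi|^2\Big|\lesssim(1+|\kappa|)\Big(\int_I\sum_j|W_j|(\mathcal V+|\kappa|)^j\Big)\int\chi|\psi|^2.\tag{4.2}$$
For $W=V$, (2.7), (2.8) and Gronwall's inequality give (4.1).

To construct $\Phi$, let $v_\varepsilon,e_\varepsilon$ be as in Lemma 2.2, and let $U_\varepsilon,V_\varepsilon$ be the matrices associated with $v_\varepsilon$. Then $e_\varepsilon\to0$ and $V_\varepsilon\to V$ in $\mathcal H^*$.

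Solve $Y_\varepsilon'=U_\varepsilon Y_\varepsilon$ with $Y_\varepsilon(t,0)=I$. The matrices $Y_\varepsilon^{\pm1}$ are bounded in $\mathcal H$. Fix $\chi_0\in C_c^\infty$ with $\int\chi_0=1$, and let $\partial^{-1}g$ be the primitive of $g$ that is orthogonal to $\chi_0$. The operator $\partial^{-1}$ is continuous on $\mathcal H^*$. Thus
$$E_\varepsilon=Y_\varepsilon\,\partial^{-1}\big(Y_\varepsilon^{-1}e_\varepsilon\sigma_1Y_\varepsilon\big)\,Y_\varepsilon^{-1}$$
tends to zero in $\mathcal H^*$, locally uniformly in $\kappa$.

The matrix $W_\varepsilon=V_\varepsilon+E_\varepsilon$ is traceless, smooth in $x$, integrable in $t$ and entire in $\kappa$. By (2.5), it satisfies the exact compatibility condition
$$W_\varepsilon'-[U_\varepsilon,W_\varepsilon]=\partial_tU_\varepsilon .$$
So we can solve $\Phi_\varepsilon'=U_\varepsilon\Phi_\varepsilon$, $\partial_t\Phi_\varepsilon=W_\varepsilon\Phi_\varepsilon$, $\Phi_\varepsilon(0,0)=I$.

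Let $\varepsilon\to0$ along a sequence. By (4.2), the $\Phi_\varepsilon$ are locally bounded in $(t,x,\kappa)$. They are equicontinuous in $x$ by the first equation, and in $\kappa$ by Cauchy's estimates. They are then equicontinuous in $t$, because $\frac d{dt}\int\chi\Phi_\varepsilon$ is uniformly integrable for each test function $\chi$.

A subsequence therefore converges locally uniformly. By the first equation it converges in $\mathcal H$. Its limit is the required $\Phi$. ∎

**Lemma 4.3.** Let $\chi\in C_c^\infty$, $\epsilon>0$ and $\phi=\operatorname{sech}x$. Let $v\in L^2_{\rm ul}$ be real with $\mathcal Y=\int\phi\mathcal V^p<\infty$. If $|\operatorname{Re}\kappa|\ge\epsilon|\kappa|$ and $|\kappa|$ is large in terms of $\epsilon$ and $\|v\|_{[1]}$, then
$$\Big|\int\chi\,(A+Bf-\omega)\Big|\lesssim_{\chi,\epsilon}|\kappa|^{-1/2}\,\mathcal Y .$$

*Proof.* We may assume $v\in C_b^\infty$. Indeed, when $v$ is mollified, the Weyl functions converge in $H^{N+1}_{\rm loc}$, by (2.9) and the weighted form of (2.2).

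Write $B=\sum_{b=0}^{2N}B_b\kappa^b$. Repeated use of $\kappa\mathbf f=\mathbf u-D\mathbf f$ gives
$$A+Bf=\Pi+\sum_{b=0}^{2N}B_b\,((-D)^b\mathbf f)_1,\tag{4.3}$$
where $\Pi$ is a polynomial in $\kappa$, $v$ and the derivatives of $v$.

We claim that $\Pi=\omega$. Put $h=\check B-2Af-Bf^2$. By (2.5) and (2.9),
$$(A+Bf)'=K'f+vh,\qquad h'+(\kappa+2vf)h=K'(1-f^2).$$
As $\kappa\to+\infty$, the second identity shows that the bounded function $h$ tends to zero uniformly. Hence $(A+Bf)'\to0$. By (2.11), the sum in (4.3) tends to zero in $L^2_{\rm loc}$. So the polynomial $\Pi'$ vanishes for every $v$. This forces $\Pi$ to be independent of $v$, and $v=0$ gives $\Pi=\omega$.

For $c\le N$, (2.11) and Hölder's inequality give
$$|\kappa|\,\|D^c\mathbf f\|_\phi+\|D^{c+1}\mathbf f\|_\phi\lesssim\|D^c\mathbf u\|_\phi\lesssim\mathcal Y^{(c+1)/p}.$$
By (2.12), $|(D^c\mathbf f)_n|\lesssim|\kappa|^{-1/2}\mathcal Y^{(c+1)/p}$ on $\operatorname{supp}\chi$ for $n\le N+1$.

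Now integrate the sum in (4.3) against $\chi$, recalling that $B_b$ has rank at most $2N+1-b$. If $b\le N$, apply (2.7) to $B_b$, integrate by parts at most $N-b$ times, and use (2.13). If $b>N$, use (2.10) to move $D^{b-N}$ onto $(\chi B_b,0,\dots)$. In both cases the result is bounded by
$$\sum_{c\le N}\ \sum_{n\le N+1}\int_{\operatorname{supp}\chi}\mathcal V^{2N+1-c}\,|(D^c\mathbf f)_n|\lesssim|\kappa|^{-1/2}\mathcal Y .\qquad∎$$

*Proof of Theorem 4.1.* Let $v$ be a weak solution and $\operatorname{Re}\kappa\ne0$. Put
$$\psi(t,x;\kappa)=\Phi(t,x;\kappa)\binom1{f(0,0;\kappa)} .$$
At $t=0$ this is the Weyl solution. By (4.1), it is the Weyl solution at every time. Hence $\psi=\psi_1\binom1f$ with $\psi_1\ne0$, and
$$(\log\psi_1)'=\kappa/2+vf,\qquad(\log\psi_1)_t=A+Bf .$$
Fix $(t,x)$ and let $\kappa\to\infty$ with $|\operatorname{Re}\kappa|\ge\epsilon|\kappa|$. Then $f\to0$ uniformly, by (2.9). Integrate the second identity against $\chi_0$, apply Lemma 4.3, and use the first identity to pass to point values. This gives
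$$\psi_1(t,x;\kappa)=e^{\kappa x/2+\omega(\kappa)t}(1+o(1)).$$

Conjugation by $\sigma_1$ replaces $\kappa$ by $-\kappa$ in both $U$ and $V$. So the matrix $\Psi$ with columns $\psi(\kappa)$ and $\sigma_1\psi(-\kappa)$ solves (2.6). By (4.1), a solution is determined by its value at $(0,0)$. Therefore
$$\Phi(t,x)\Psi(0,0)=\Psi(t,x)=(I+o(1))\,e^{(\kappa x/2+\omega t)\sigma_3}.$$

Let $\tilde v$ be another weak solution with the same initial value. Then $\tilde\Psi(0,0)=\Psi(0,0)$, so
$$\Phi(t,x)\tilde\Phi(t,x)^{-1}=\Psi(t,x)\tilde\Psi(t,x)^{-1}\longrightarrow I$$
in every region $|\operatorname{Re}\kappa|\ge\epsilon|\kappa|$.

The left side is entire. It has finite order, by (4.1) and the equation $\Phi'=U\Phi$ at $t=0$. For small $\epsilon$, the Phragmén–Lindelöf principle bounds it in the two remaining sectors. By Liouville's theorem it equals $I$. Thus $\Phi=\tilde\Phi$ everywhere, and $U=\Phi'\Phi^{-1}$ gives $v=\tilde v$. ∎

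**Corollary 4.4.** A sequence of weak solutions of (M$_\tau$) for which (1.2) is uniformly bounded has a subsequence that converges, in $C_tH^{-1}_{\rm loc}$ and in $L^2_{\rm loc}([-T,T]\times\mathbb R)$, to a weak solution. If the initial values converge in distributions, the whole sequence converges.

*Proof.* By (2.7) and (2.8),
$$\partial_tv_n\ \text{ is bounded in }\ L^{p/(p-1)}_tH^{-N-2}(I),\ \text{ uniformly over unit intervals }I.\tag{4.4}$$
The Arzelà–Ascoli theorem gives a subsequence converging in $C_tH^{-1}_{\rm loc}$. By interpolation it converges in $L^2_tH^{N-1}_{\rm loc}$, while $v_n^{(N)}$ converges weakly in $L^2_{\rm loc}$.

In the decomposition (2.7) of $K$, each $P_j$ has the form $Pv^{(N)}+\tilde P$. Here $P$ and $\tilde P$ involve only lower derivatives, and have ranks at most $N$ and $p-1$. They converge in measure and are bounded in $L^{p/N}_{\rm loc}$ and $L^{p/(p-1)}_{\rm loc}$. Hence they converge in $L^2_{\rm loc}$ and $L^1_{\rm loc}$, and the limit solves (M$_\tau$). The last statement follows from Theorem 4.1. ∎

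## 5. Proofs of the main results

**Theorem 1(b)** follows from Theorem 4.1 and Lemma 2.3.

**Theorem 1(a).** Let $\theta$ be any weight, and let $\|q_0\|_{X_\theta}\le M$. Choose a real Schwartz function $\chi$ with $\chi(0)=1$ and Fourier support in $[-\frac18,\frac18]$. For dyadic $n$, the Schwartz functions $q_{0,n}=\chi(x/n)\,(q_0)_{\le n}$ have $X_\theta$ norm $O(M)$ and converge to $q_0$ in $H^{-1}_{\rm loc}$. Let $q_n$ be the corresponding solutions.

Lemmas 2.1 and 2.3 and Theorem 3.1 bound $q_n$ in $L^\infty([-T,T];X_\theta)$. They also bound $q_n^{(N-1)}$ in $L^2([-T,T]\times I)$, because $|q^{(N-1)}|\lesssim\mathcal V^{N+1}$.

Consequently, for every $\tau\ge\tau_*(N,r,T,M)$, the functions $v_\tau[q_n(t)]$ solve (M$_\tau$) and obey the bounds of Theorem 3.1. By Lemma 2.1 and Corollary 4.4, they converge to a weak solution $v$ with $v(0)=v_\tau[q_0]$. It obeys the same bounds, and
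$$q_n\to q:=v'+v^2-\tau^2\quad\text{in }\mathcal D'((-T,T)\times\mathbb R).$$
In particular, the distribution $q$ does not depend on $\theta$, $\tau$ or $T$. By Lemma 2.2 it solves (KdV$_N$).

Every compact subset of $X^s$ is bounded in some $X_\theta$ with $\theta_\kappa/\kappa^{s+1}\to\infty$. Use such a weight for $q_0\in X^s$. Then the high frequencies of $v(t)$ are small in $Y_{\kappa^{s+1}}$, uniformly in $t$. By (4.4), each $v_\kappa$ is continuous in time with values in $L^\infty$. Hence $v\in C_tY_{\kappa^{s+1}}$ and $q\in C_tX^s$.

Since $\|v(t)-\tau\|_{[1]}$ is bounded independently of $\tau$, Lemma 2.1 gives $v(t)=v_\tau[q(t)]$ for large $\tau$. So $q$ is admissible. Finally, (1.3) follows by lower semicontinuity from the bounds on $q_n$ with $\theta_\kappa=\kappa^{s+1}$.

**Theorem 1(c).** The group property follows from uniqueness. Approximation by Schwartz data was shown above. The statement about $H^{-1}_{\rm loc}$ convergence follows from the bounds above with $\theta\equiv1$, Lemma 2.1 and Corollary 4.4.

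Now let $q_{0,n}\to q_0$ in $X^s$. These data are bounded in a single $X_\theta$ with $\theta_\kappa/\kappa^{s+1}\to\infty$. Fix a large $\tau$, and let $v_n,v$ be the associated weak solutions. They are bounded in $L^\infty_tY_\theta$, and $\|v_n(0)-v(0)\|_{[1]}\to0$. It suffices to show that $(v_n-v)_\kappa\to0$ uniformly on $[-T,T]\times\mathbb R$ for each $\kappa$.

Otherwise $|(v_n-v)_\kappa(t_n,x_n)|\ge c>0$ along a subsequence. By Corollary 4.4, the translates $v_n(t,x+x_n)$ and $v(t,x+x_n)$ converge, along a further subsequence, to two weak solutions. These are distinct but have the same initial value. This contradicts Theorem 4.1.

**Theorem 1(d).** We follow the idea of [Mo]. Take $\tau=0$ and $v_{0,n}=\chi(x)\cos nx$, where $\chi\in C_c^\infty$ is real and nonzero. Then
$$q_{0,n}=v_{0,n}'+v_{0,n}^2\longrightarrow\tfrac12\chi^2\quad\text{in }H^{s'}(\mathbb R)\text{ for every }s'<-1 .$$
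The functions $v_{0,n}$ are bounded in $L^2(\mathbb R)$, hence in $Y_\theta$ for $\theta\equiv1$, and they tend to zero weakly. By Lemma 2.3, Theorem 3.1 and Corollary 4.4, $v_n\to0$ in $L^2_{\rm loc}(\mathbb R^2)$. Thus $q_n=v_n'+v_n^2\to0$ in distributions. The smooth solution with datum $\frac12\chi^2$ does not vanish on any strip $(0,T)\times\mathbb R$. ∎

**Corollary 2.** The first two statements follow from Theorem 1, (1.1) and the identity $\bigcap_sX^s=C_b^\infty$.

For the third, fix $\frac12<s<\sigma-N$. The translates of $q_0$ are precompact in $L^\infty$ and bounded in $H^\sigma_{\rm ul}$, so they are precompact in $X^s$. The flow is continuous and commutes with translations. Hence the translates of $q(t)$ are precompact in $X^s\subset C_b$, which is Bochner's criterion for almost periodicity. ∎

## References

[Be] C. Bennewitz, A proof of the local Borg–Marchenko theorem, *Comm. Math. Phys.* 218 (2001).

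[BDGL] I. Binder, D. Damanik, M. Goldstein, M. Lukić, Almost periodicity in time of solutions of the KdV equation, *Duke Math. J.* 167 (2018).

[BKV] B. Bringmann, R. Killip, M. Vişan, Global well-posedness for the fifth-order KdV equation in $H^{-1}(\mathbb R)$, *Ann. PDE* 7 (2021).

[CKV] A. Chapouto, R. Killip, M. Vişan, Bounded solutions of KdV: uniqueness and the loss of almost periodicity, arXiv:2209.07501.

[DG] D. Damanik, M. Goldstein, On the existence and uniqueness of global solutions for the KdV equation with quasi-periodic initial data, *J. Amer. Math. Soc.* 29 (2016).

[Ka] T. Kato, On the Cauchy problem for the (generalized) Korteweg–de Vries equation, *Adv. Math. Suppl. Stud.* 8 (1983).

[KKL] F. Klaus, H. Koch, B. Liu, Well-posedness for the KdV hierarchy, arXiv:2309.12773.

[Kl] F. Klaus, Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\mathbb R)$, arXiv:2609.29147.

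[KMV] R. Killip, J. Murphy, M. Vişan, Invariance of white noise for KdV on the line, *Invent. Math.* 222 (2020).

[Ko] S. Kotani, Construction of KdV flow: a unified approach, arXiv:2107.05428.

[KT] T. Kappeler, P. Topalov, Global wellposedness of KdV in $H^{-1}(\mathbb T,\mathbb R)$, *Duke Math. J.* 135 (2006).

[KV] R. Killip, M. Vişan, KdV is well-posed in $H^{-1}$, *Ann. of Math.* 190 (2019).

[L] T. Laurens, Global well-posedness for $H^{-1}(\mathbb R)$ perturbations of KdV with exotic spatial asymptotics, *Comm. Math. Phys.* 397 (2023).

[Mo] L. Molinet, A note on ill posedness for the KdV equation, *Differential Integral Equations* 24 (2011).

[O] Z. Ouyang, Unconditional uniqueness of KdV and mKdV Green solutions at low regularity, arXiv:2611.09885.

[Z] S. Zhang, Asymptotics of Titchmarsh–Weyl functions near the real axis and an application to the KdV hierarchy, arXiv:2608.06034.
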